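\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{property}{Property}
\newtheorem{cor}{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\spn}{\operatorname{sp}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\runin}[1]{\smallskip\noindent{\bfseries #1}}

\title{A Polynomial-Time Approximation Scheme for\\ Steiner Arborescences in Planar Acyclic Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A flow map joins a source to $k$ targets by a tree that keeps moving away from the source. On a planar network, finding the cheapest such tree is the \emph{directed Steiner tree} problem in a planar acyclic graph. We give a deterministic polynomial-time approximation scheme for this problem, with arbitrary non-negative costs. The best published ratio was $O(\log k)$. We also obtain approximation schemes for the cheapest shortest-path tree and the cheapest angle-restricted tree in a planar network.

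The algorithm is a dynamic program over intervals of a tour around the previous solution. Its analysis rests on a new theorem about \emph{chord diagrams}: if non-crossing weighted chords are drawn on both sides of a path, then we can delete an $\eps$-fraction of the chord weight, and no edge of the path, so that the treewidth becomes bounded.
\end{abstract}

\section{Introduction}

Flow maps show how goods or people spread from a source to a number of targets. The flow is drawn as a tree, which should be short and should never turn back towards the source. Buchin, Speckmann and Verbeek~\cite{BSV} model this by \emph{flux trees}, whose arcs deviate by at most an angle $\alpha<\pi/2$ from the radial direction. They prove that optimal flux trees are NP-hard to compute and give a constant-factor approximation, which tolerates obstacles of a special shape. They also observe that maps of trade often follow real shipping routes, in which case the tree must be chosen from a given network. Chip designers face a similar task when they ask for a cheap tree that reaches every sink along a shortest path~\cite{CKL}.

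These problems share two features: the routes lie in the plane, and every route makes progress. In this paper we show that, on a given network, these two features alone suffice to approximate the optimum arbitrarily well.

Our input is a planar directed acyclic graph $G$ with $n$ vertices, arc costs $c\ge 0$, a \emph{root} $r$, and \emph{terminals} $t_1,\dots,t_k\neq r$ that are reachable from $r$. A \emph{Steiner arborescence} is a tree in $G$ that is directed away from $r$ and contains all terminals. We always assume that its leaves are terminals. We denote the minimum cost of a Steiner arborescence by $\OPT$. The problem is NP-hard, since it contains the rectilinear Steiner arborescence problem~\cite{Rao,ShiSu}.

\runin{Related work.} Without planarity, the best ratio known in polynomial time is $O(k^\eps)$~\cite{Charikar}, and a ratio of $O(\log^{2-\eps}k)$ is unlikely to be achievable even in acyclic graphs~\cite{HK}. For planar digraphs, Friggstad and Mousavi~\cite{FM} give an $O(\log k)$-approximation. They also obtain a constant ratio when no two non-terminals are adjacent~\cite{FMqb}. Their separator method has been extended to the flow relaxation~\cite{CJKZZ} and to length constraints~\cite{CJ,HHJK}, with logarithmic or polylogarithmic ratios. We know of no published improvement on $O(\log k)$ for planar acyclic graphs. Polynomial-time approximation schemes (PTASs) are known for undirected planar graphs~\cite{BKM} and for rectilinear Steiner arborescences in the empty plane~\cite{LuRuan}. Both patch a solution by cheap local detours, which an arbitrary acyclic graph need not offer.

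We build on several earlier ideas. Erickson \emph{et al.}~\cite{EMV} solve instances with all terminals on one face by dynamic programming over intervals. Klein and Marx~\cite{KM} use unions of intervals of a previously computed tour, and Marx \emph{et al.}~\cite{MPP} describe sets of terminals by means of a fixed tree. Both papers concern exact subexponential algorithms for the travelling salesman problem. Baker's method~\cite{Baker} deletes a small part of a planar graph to bound its treewidth (see also~\cite{Dvorak}), but it gives no way to protect a prescribed spanning path, which is what we need. Our chains are the usual long-path decomposition~\cite{BFC}. Our way of sampling words, with periodic words treated separately, is modelled on marker constructions such as string synchronizing sets~\cite{KK}.

\runin{Results and organization.} We show that for every $\eps>0$ a Steiner arborescence of cost at most $(1+\eps)\OPT$ can be computed deterministically in time $n^{f(\eps)}$ (Theorem~\ref{thm:main}). In Section~\ref{sec:hybrid} we encode an arbitrary solution $S$ and an optimal solution $T$ in a chord diagram. From it we derive a \emph{hybrid} of $S$ and $T$ that costs little more than $T$ and has a simple structure relative to $S$. This uses a theorem on thinning chord diagrams (Theorem~\ref{thm:chords}), which we prove in Section~\ref{sec:thinning}. In Section~\ref{sec:computing} we give a dynamic program that knows only $S$ and does at least as well as the hybrid. Iterating it yields the PTAS, which we then apply to flux trees and shortest-path trees in networks.

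The function $f$ is doubly exponential, so the scheme is not practical. Our proof also does not extend to planar digraphs with directed cycles.

\section{Hybrids of two arborescences}\label{sec:hybrid}

Fix a planar embedding of $G$, two Steiner arborescences $S$ and $T$, and $\delta\in(0,1/2]$. We construct a set $F$ of arcs of $S$ and $T$, together with a plane graph that describes it. We show that $F$ is feasible (Property~\ref{p:closed}) and cheap (Property~\ref{p:cost}), that the graph has bounded treewidth (Property~\ref{p:tw}), and that a part of $F$ with a short boundary depends on the rest only through few vertices (Property~\ref{p:sources}). The algorithm never computes these objects.

\runin{Chord diagrams.} A \emph{chord diagram} consists of points on a line and of \emph{upper} and \emph{lower chords}, each of which joins two points. Every point is an endpoint of at most one chord, and chords on the same side do not cross. The \emph{graph} of the diagram consists of the chords and the path through the points. The following theorem is proved in Section~\ref{sec:thinning}.

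\begin{theorem}\label{thm:chords}
For every $\delta\in(0,1/2]$ there is a number $w=2^{2^{O(\delta^{-1}\log\delta^{-1})}}$ with the following property. From any chord diagram with non-negative chord weights we can delete chords of at most a $\delta$-fraction of the total weight, such that the graph of the remaining diagram has treewidth at most $w$.
\end{theorem}

Since this holds for all weights, the minimax theorem gives for every diagram a list $X_1,\dots,X_N$ of sets of chords, possibly with repetitions, such that deleting any one $X_i$ leaves treewidth at most $w$, and every chord lies in at most $\delta N$ of the sets.

\runin{The diagram of $S$ and $T$.} We treat an arc that lies in both trees as two parallel arcs. Let $Y$ be the set of common vertices of $S$ and $T$; it contains $r$ and all terminals. Cutting both trees at $Y$ decomposes them into \emph{branches}. A branch is an arborescence whose root and leaves lie in $Y$, whose other vertices do not, and whose root has a single outgoing arc, the \emph{root arc}. Every $y\in Y\setminus\{r\}$ is a leaf of exactly one $S$-branch and one $T$-branch. We say that the latter \emph{feeds} the former.

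The \emph{tour} is a closed curve that runs closely around $S$, starting at $r$. It passes every arc of $S$ twice. The part between two consecutive passes, both included, is a \emph{corner} of the vertex at which the two arcs meet. Every end of an arc of $T$ at a vertex of $Y$ crosses the tour in a corner of that vertex, at a \emph{port}. We view the tour as a line, with $S$ above and the $T$-branches below, and define a diagram on it as follows.
\begin{itemize}\itemsep0pt
\item There is a point for every pass of an arc of $S$, for every port, and for every terminal. The point of a terminal lies in its first corner.
\item For every $S$-branch, an upper chord joins the two passes of its root arc.
\item For every $T$-branch $L$ we walk around $L$, starting at its first port. The walk meets the ports of $L$ in their order on the line and passes every arc twice. We add a point for every pass, in this order. The first lies just before the first port, and every other lies just after the port met most recently. A lower chord joins the two passes of each arc.
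\end{itemize}
The \emph{points of $L$} are its ports and passes. The first and the last are joined by the \emph{outer chord} of $L$. Every port has a pass of its own arc in the same corner. The $T$-branches are disjoint below the line, so the points of two of them do not interlace, and lower chords do not cross.

We close the path through the points to a cycle, so that every face is either upper or lower. We then add dummy lower chords, on new points, until every lower face has at most three chords on its boundary. Let $M$ be the resulting plane graph. Its lower faces and lower chords form a tree of maximum degree three. The \emph{face of an $S$-branch} is the upper face directly under its chord. All ports at the leaves of the branch lie on this face.

A lower chord \emph{belongs to} the innermost $T$-branch whose outer chord equals or encloses it, if there is one. The chords of the arcs of $L$ belong to $L$, and a lower chord that does not belong to $L$ encloses all or none of the points of $L$.

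\runin{The hybrid.} Let $X$ be one of the sets $X_1,\dots,X_N$ for this diagram. A $T$-branch is \emph{bad} if its outer chord is in $X$. We obtain $M_0$ from $M$ by deleting $X$ and all chords that belong to bad branches. Then $\tw(M_0)\le w+1$, and all points of a bad branch lie on one lower face of $M_0$.

For a lower face $f$ of $M_0$, let $\mathcal K(f)$ be the set of $S$-branches fed by the bad branches in $f$. The two most expensive members of $\mathcal K(f)$, or all if there are fewer, are \emph{spared} in $f$. A bad branch in $f$ is \emph{restored} if it feeds a branch that is spared in $f$. Let $M_1$ be $M_0$ together with the outer chords of the restored branches. The \emph{hybrid} $F$ consists of
\begin{itemize}\itemsep0pt
\item all $T$-branches that are not bad or are restored, and
\item all $S$-branches whose chord is in $X$, or that lie in some $\mathcal K(f)$ and are not spared in $f$.
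\end{itemize}
We call a set of arcs \emph{closed} if every terminal, and every tail of one of its arcs other than $r$, is the head of one of its arcs. A closed set contains a Steiner arborescence: if we follow arcs backwards from a terminal, we must arrive at $r$. This is the only place where we use that $G$ is acyclic.

\begin{property}\label{p:closed}
The hybrid is closed.
\end{property}
\begin{proof}
A tail outside $Y$ has its incoming arc in the same branch. Let $y\in Y\setminus\{r\}$. If the $T$-branch with leaf $y$ is not in $F$, then it is bad and not restored. So the $S$-branch with leaf $y$ is not spared in the corresponding face, and is in $F$.
\end{proof}

A \emph{block} consists of the two endpoints of a chord of $M_1$, or of a single point that is not on such a chord. A block \emph{carries} an arc of $F$ if it contains a pass of that arc. So every block carries at most one arc, and every arc of $F$ is carried by one or two blocks. Let $c^*(F)$ be the sum over all blocks of the cost of the arc carried.

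\begin{property}\label{p:cost}
For some $X$ in the list, $c^*(F)\le c(T)+26\,\delta\,(c(S)+c(T))$.
\end{property}
\begin{proof}
Choose $X$ uniformly from the list. Every lower chord is missing from $M_0$ with probability at most $2\delta$. So the arcs of $T$ contribute at most $(1+2\delta)c(T)$ in expectation. The $S$-branches with their chord in $X$ have expected cost at most $\delta c(S)$. We show that the unspared members of the sets $\mathcal K(f)$ have expected cost at most $12\delta c(S)$. Since every arc is carried at most twice, the claim follows.

A face $f$ of $M_0$ that contains a bad branch is a subtree, with at least one edge, of the tree of lower faces of $M$. Collect these subtrees for all $N$ choices of $X$. Every node of the tree lies in at most $3\cdot2\delta N$ of them. Colouring the subtrees greedily, in order of the depth of their top nodes, partitions them into at most $6\delta N$ classes of pairwise disjoint subtrees.

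Fix a class and a threshold $\theta\ge0$. Let $\mathcal K_\theta$ be the set of $S$-branches of cost more than $\theta$. Join every $f$ in the class to the members of $\mathcal K(f)\cap\mathcal K_\theta$. This simple bipartite graph is planar: its vertices are disjoint connected regions below the line and distinct faces above it, and adjacent regions touch at a port. So every subgraph has at most twice as many edges as vertices. Discarding all $f$ of degree at most two, we get
\[
\sum_f \max\bigl(0,\,|\mathcal K(f)\cap\mathcal K_\theta|-2\bigr)\le 2|\mathcal K_\theta| .
\]
The term for $f$ counts the unspared members of $\mathcal K(f)$ of cost more than $\theta$. Integrating over $\theta$ shows that the unspared branches of one class cost at most $2c(S)$. Summing over the classes and dividing by $N$ gives $12\delta c(S)$.
\end{proof}

Restoring chords can increase the treewidth, but only by a constant factor. To see this, define the \emph{face distance} between two vertices of a plane graph as the least length of a sequence of faces that leads from one to the other, where consecutive faces share a vertex.

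\begin{lemma}\label{lem:faces}
Let $H_0$ be a connected spanning subgraph of a plane graph $H_1$. If any two vertices on a common face of $H_0$ have face distance at most $d$ in $H_1$, then $\tw(H_1)=O(d\,(\tw(H_0)+1))$.
\end{lemma}
\begin{proof}
The planar graph $H_1$ has a $t\times t$ grid minor with $t=\Omega(\tw(H_1))$~\cite{RST}. We may assume that $t$ is large compared to $d$. In the central $t/3\times t/3$ part take every $(2d+1)$-th row and column, as connected subgraphs of $H_1$. Two vertices in different chosen rows are separated by $2d$ disjoint nested cycles, so their face distance exceeds $2d$. The same holds for columns.

Replace every edge of these subgraphs that is not in $H_0$ by the boundary of the face of $H_0$ that contains it. This gives connected subgraphs of $H_0$, and every added vertex is within face distance $d$ of its row or column. So $H_0$ has $\Omega(t/d)$ disjoint rows and as many disjoint columns, and every row meets every column. The unions of a row and a column form a bramble of order $\Omega(t/d)$. Hence $\tw(H_0)+1=\Omega(t/d)$~\cite{ST}.
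\end{proof}

\begin{property}\label{p:tw}
The treewidth of $M_1$ is $O(w)$.
\end{property}
\begin{proof}
A face $f$ of $M_0$ is either a face of $M_1$, or is cut into faces that are each incident to the outer chord of a restored branch $L$. All points of $L$ lie on one face of $M_1$, and one of them lies on the face of a branch that is spared in $f$. At most two branches are spared in $f$. So in $M_1$ every vertex on $f$ is within face distance three of one of two fixed vertices. The boundary of $f$ is connected, hence Lemma~\ref{lem:faces} applies with $d=13$.
\end{proof}

Let $U$ be a union of blocks. A \emph{change} is a pair of consecutive points of which exactly one lies in $U$. A vertex of $G$ is a \emph{source} of $U$ if it is a terminal with its point in $U$ or the tail of an arc carried by $U$, but is not the head of an arc carried by $U$.

\begin{property}\label{p:sources}
If $U$ has $j$ changes, then it has at most $\sigma(j)=j^2+5j+1$ sources.
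\end{property}
\begin{proof}
Call a $T$-branch $L$ of $F$ \emph{split} if it has points both in and outside $U$. The outer chord of $L$ is in $M_1$, so its endpoints are both in $U$ or both outside. Hence it strictly encloses a maximal run of points of the other kind that contains a point of $L$. The branch $L$ is the innermost one whose outer chord encloses this run. So at most $j$ branches are split. The passes of $L$ in $U$ form at most $j+1$ stretches of the walk around $L$. Each stretch traverses a subtree, in which only the top vertex is not a head. So the tails of arcs of split branches account for at most $j(j+1)$ sources.

Every other source $x$ has a corner that contains a point of $U$, and lies in $Y$ or in an $S$-branch of $F$. Consider the paths in $S$ from $r$ to the vertices that have a change in one of their corners. We call these vertices, the root, and the vertices where the paths diverge \emph{key vertices}. There are at most $2j+1$ of them, and they divide the union of the paths into at most $2j$ \emph{key paths}. An arc of $S$ is \emph{cut} if exactly one of its passes is in $U$, that is, if an odd number of changes lies between its passes. So every cut arc is on a key path, and on each key path all arcs or none are cut.

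Assume that $x$ is not a key vertex, and let $e$ be its incoming arc in $S$. No corner of $x$ contains a change. At most one outgoing arc of $x$ is cut, and only if $e$ is cut. So at least one pass of $e$ is in $U$, and since $x$ is a source, $e\notin F$. Hence $x\in Y$, and the arc of $T$ into $x$ is in $F$. That arc has a pass in a corner of $x$, so not all corners of $x$ lie in $U$, and $e$ is cut. The $S$-branch of $e$ is not in $F$, so its chord is in $M_1$ and its root arc is not cut. Therefore this root arc is not on the key path of $e$, and $x$ is the first vertex of $Y$ on that key path. There are at most $2j$ such vertices.
\end{proof}

\section{Thinning chord diagrams}\label{sec:thinning}

In this section we prove Theorem~\ref{thm:chords}. The points are consecutive integers, and $C$ is the total weight of the chords. We recursively split the points into \emph{regions} that consist of few runs of consecutive points, and delete the chords that a split cuts. The difficulty is that a chord might be at risk on every level of the recursion. So once a split has threatened a chord, we make the chord \emph{visible}, and later splits do not cut it. Visible chords can interlock to form large grids, which would leave no suitable split. We prevent this by deleting a few chords at random.

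We use the following constants. Let $p=\delta/15$, $q=\lceil 1/p\rceil$ and $m=\lceil p^{-1}\ln p^{-1}\rceil$, so that $(1-p)^m\le p$. Let $\nu$ be the least integer with $(1-p/m)^\nu\le p/m$. Put $\ell_0=1$ and
\[
d_j=\nu\,\ell_{j-1},\qquad n_j=(q d_j^2+1)\,d_j,\qquad \ell_j=3n_j \qquad (1\le j\le 2m),
\]
and let $\lambda=\ell_{2m}$. Note that $\lambda=2^{2^{O(m)}}$.

\subsection{Chains and walks}

The chords on one side form a forest under nesting. Link every chord that has children to a child in which a heaviest downward path starts. This partitions the chords into \emph{chains}. By construction:
\begin{itemize}
\item[(A)] A chain weighs at least as much as any set of pairwise nested chords that is enclosed by one of its chords.
\end{itemize}
If the outermost chord of a chain $P$ joins $a<b$, then the \emph{span} of $P$ is the open real interval $\spn(P)=(a-\frac12,b+\frac12)$. We fix a \emph{reflection} $\iota_P$, a decreasing involution of $\spn(P)$ that exchanges the endpoints of every chord of $P$. The \emph{endpoints of $P$} are the endpoints of all its chords. The spans on one side are nested or disjoint, and:
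\begin{itemize}
\item[(B)] If $Q\ne P$ lies on the same side as $P$ and $\spn(Q)\subseteq\spn(P)$, then the closure of $\spn(Q)$ lies strictly between two consecutive endpoints of $P$.
\end{itemize}

A \emph{state} of the recursion consists of a region $U$, a set of \emph{visible} chains, and a set of half-integers called \emph{marks}. We regard a maximal run $a,\dots,b$ of $U$ as the interval $(a-\frac12,b+\frac12)$. The marks include the ends of all runs, and all ends of spans of visible chains that lie in a run. They cut the runs into open \emph{segments}. We write $s$ for the number of segments and $\Omega$ for their union. A chord is \emph{alive} if it has not been deleted and both its endpoints are in $U$. It is visible if its chain is. As the recursion descends, regions only shrink, and marks and visible chains are only added. Making a chain visible is called \emph{exposing} it.

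Let $x\in\Omega$ be a real number and fix a side. Let $P$ be the innermost visible chain on this side whose span contains $x$. If $\iota_P(x)\in\Omega$, and $P$ is also the innermost such chain for $\iota_P(x)$, then there is a \emph{step} from $x$ to $\iota_P(x)$ \emph{through} $P$. Otherwise $x$ has no step on this side. Steps are reversible, and by~(B) every alive visible chord is a step. A \emph{walk} is a sequence of steps on alternating sides, and its \emph{word} is the sequence of their chains. The following is immediate from the definition.
\begin{itemize}
\item[(C)] A walk whose chains were all visible in an earlier state was already a walk in that state.
\end{itemize}

Suppose that all points of an interval $J$, which may be a single point, have a walk with the word $P_1\cdots P_\ell$. Let $J_0=J$ and $J_i=\iota_{P_i}(J_{i-1})$ be the \emph{images} of $J$. We say that $J$ is \emph{blocked} if, for some $i$, no alive chord of $P_i$ has an endpoint in $J_{i-1}$.

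\subsection{Random deletions}

We delete chords by three rules. The first is applied before the recursion starts and handles walks through many different chains.

For a chain $P$ and $x\in\spn(P)$ we define a \emph{canonical word} $Q_1Q_2\cdots$, which does not depend on any state. Let $Q_1=P$, $y_1=\iota_P(x)$ and $I_1=\spn(P)$. Let $Q_{i+1}$ be the innermost chain on the side opposite to $Q_i$ whose span contains $y_i$ and whose closed span is not contained in $I_i$. The word ends if there is no such chain. Otherwise put $y_{i+1}=\iota_{Q_{i+1}}(y_i)$ and $I_{i+1}=\iota_{Q_{i+1}}(I_i\cap\spn(Q_{i+1}))$.

\begin{description}
\item[Rule 1.] Colour every chain red independently with probability $p$. Delete a chord of $P$ if $P$ is red. Also delete it if, for one of its endpoints $x$, the canonical word of $P$ and $x$ contains at least $m$ different chains and none of the first $m$ of them is red.
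\end{description}
This rule deletes a given chord with probability at most $p+2(1-p)^m\le 3p$. The next lemma shows that these two words per chord control the walks in all states.

\begin{lemma}\label{lem:many}
Suppose that all points of an interval $J$ have a walk with the word $P_1\cdots P_\ell$, and that this word contains at least $2m$ different chains. Then $J$ is a union of at most three blocked intervals.
\end{lemma}
\begin{proof}
We may assume that no $P_i$ is red and that every $J_{i-1}$ contains an endpoint of $P_i$, since otherwise $J$ is blocked. Take the convex hull of the endpoints of $P_i$ in $J_{i-1}$ and map it back to an interval $[a_i,b_i]\subseteq J$. Let $a=\max a_i$ and $b=\min b_i$. The part of $J$ to the left of $a$ is blocked, and so is the part to the right of $b$. It remains to show that $[a,b]$ is blocked if $a\le b$.

Let $x_0,\dots,x_\ell$ be the walk of a point of $[a,b]$, and fix an index $i$. Put $I_i=\spn(P_i)$ and $I_h=\iota_{P_h}(I_{h-1}\cap\spn(P_h))$ for $h>i$. These intervals do not depend on $x_0$, and $J_h\subseteq I_h$ by induction. We say that $i$ \emph{fails forward at $h$} if $h>i$ is the first index for which the closure of $\spn(P_h)$ is contained in $I_{h-1}$.

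The point $x_{h-1}$ lies in the convex hull of the endpoints of $P_h$ in $J_{h-1}$. So by~(B), every chain nested in $P_h$ whose span contains $x_{h-1}$ has its closed span in $J_{h-1}\subseteq I_{h-1}$. It follows that if $i$ does not fail forward, then the canonical word of $P_i$ and $x_{i-1}$ begins with $P_i\cdots P_\ell$. We define backward intervals and \emph{failing backward} in the same way, using the word $P_iP_{i-1}\cdots P_1$. If $i$ does not fail backward, then the canonical word of $P_i$ and $x_i$ begins with $P_i\cdots P_1$.

Let $i$ be the largest index that does not fail backward; the index~1 does not. Suppose that $i$ fails forward at $h$. The first backward interval of $h$ is $\spn(P_h)\subseteq I_{h-1}$. We have $\iota_{P_g}(I_g)\subseteq I_{g-1}$ for $i<g<h$. So for $g=h-1,\dots,i$, the backward interval of $h$ that is tested against $P_g$ lies in $I_g\subseteq\spn(P_g)$, and $h$ does not fail at $g$. The next backward interval of $h$ lies in $\spn(P_i)$, which is the first backward interval of $i$. All further steps preserve this containment. So $h$ does not fail backward, contradicting the choice of $i$.

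Hence $i$ fails in neither direction. One of the words $P_i\cdots P_\ell$ and $P_i\cdots P_1$ contains at least $m$ different chains, none of them red. So if $x_{i-1}$ and $x_i$ are joined by a chord of $P_i$, then Rule~1 has deleted it.
\end{proof}

The other two rules handle walks through few chains. They are applied, with fresh random choices, directly after a chain $P$ has been exposed. For an endpoint $x$ of an alive chord of $P$, let $\omega(x)$ be the word of the maximal, possibly infinite, walk from $x$ that starts through $P$ in this state.

\begin{description}
\item[Rule 2.] For $1\le j\le 2m$, colour every word of length $n_j$ that starts with $P$ blue, independently with probability $p/m$. Delete the chord at $x$ if, for some $j$, the prefix of length $n_j$ of $\omega(x)$ is blue. Also delete it if, for some $j$, the first $2n_j$ letters of $\omega(x)$ contain at least $\nu$ different subwords of length $n_j$ that start with $P$, and none of these subwords is blue.
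\end{description}

Let $u$ be a word of even length $\pi$ that starts with $P$. The composition of its reflections is an increasing homeomorphism between two open intervals. We extend it to an increasing homeomorphism $g_u$ of $\mathbb R$. In every component of the set of points not fixed by $g_u$ we choose a base point $z$. We put $\kappa_u=i$ on the interval from $g_u^i(z)$, included, to $g_u^{i+1}(z)$, excluded, for all $i\in\mathbb Z$. Then $\kappa_u$ is monotone on each component, and $\kappa_u(g_u(x))=\kappa_u(x)+1$.

\begin{description}
\item[Rule 3.] For every such word $u$ choose a uniformly random residue $\theta_u$ modulo $q\pi^2$. Delete the chord at $x$ if, for some prefix $u$ of $\omega(x)$ of even length, $g_u(x)\ne x$ and $\kappa_u(x)\equiv\theta_u$.
\end{description}

For a given endpoint, Rule~2 applies with probability at most $2m\,(p/m+(1-p/m)^\nu)\le 4p$, and Rule~3 with probability at most $\sum_{\pi\text{ even}}1/(q\pi^2)\le p$. We will expose every chain at most once. So the three rules together delete chords of expected weight at most $13pC$.

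A \emph{high power} is a word $u^{q\pi^2+1}$, where $u$ has even length $\pi$ and the first chain of $u$ was exposed last among the chains of $u$.

\begin{lemma}\label{lem:few}
Let $j\le 2m$. Suppose that all points of an interval $J$ have a walk with the same word, which has length $\ell_j$ and contains at most $j$ different chains. Then $J$ is blocked, or the word contains a high power.
\end{lemma}
\begin{proof}
We use induction on $j$; for $j=0$ there is no such word. Let $P$ be the chain of the word that was exposed last. If some subword of length $\ell_{j-1}$ avoids $P$, we apply induction to this subword and the corresponding image of $J$. Otherwise $P$ occurs at least $\nu$ times among the first $d_j$ letters. Consider the subwords of length $n_j$ that start at these occurrences.

Suppose that two of them are equal and start at distance $\pi<d_j$. Then $\pi$ is even, since sides alternate. From the earlier occurrence on, the word has period $\pi$ for at least $n_j\ge(q\pi^2+1)\pi$ letters. This is a high power.

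Now suppose that they are all different. By~(C), the walks that we consider were walks when $P$ was exposed. Take the $2n_j$ letters that start at the first occurrence of $P$. If they contain a blue subword of length $n_j$ that starts with $P$, then the first part of Rule~2 blocks $J$ at the start of this subword. If not, then the second part blocks $J$ at the first occurrence of $P$.
\end{proof}

\subsection{Splitting a region}

We call a subset of $\Omega$ \emph{saturated} if every alive visible chord has both or neither of its endpoints in it.

\begin{lemma}\label{lem:cover}
In every state, $\Omega$ can be covered by $O(\lambda s)$ saturated sets. Each of them is a union of at most $8(\lambda+1)$ intervals, and each of these intervals lies in a segment.
\end{lemma}
\begin{proof}
The points that have a step on a given side form disjoint open intervals, which we call \emph{pieces}. Each piece lies in a segment and is mapped onto a piece by a single reflection. Every end of a piece is a mark or corresponds to a mark under this reflection. So there are at most $2s$ pieces on each side. We cut the segments at all points from which a walk of length less than $\lambda$, possibly zero, leads to an end of a piece. The cut points and the open intervals between them form $O(\lambda s)$ \emph{cells}.

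Fix a cell $J$ and a side. Follow the walks that start in $J$ on this side, for $\lambda$ steps or until they end. They all have the same word, and every image of $J$ lies in a segment. We stop each walk at a point $y$ such that
\begin{itemize}\itemsep0pt
\item[(a)] no alive visible chord leaves $y$ on the next side, or
\item[(b)] the next step from $y$ is taken by one of these walks before it stops.
\end{itemize}
We show that this can be done such that the visited points form at most $4(\lambda+1)$ intervals. The points visited from $J$ for the two starting sides then form a saturated set that contains $J$, which proves the lemma.

If the walks end after fewer than $\lambda$ steps, then (a) holds at their ends. If $J$ is a union of at most three blocked intervals, then we stop each of them where it is blocked. By Lemmas~\ref{lem:many} and~\ref{lem:few}, the only remaining case is that the word contains a high power $u^{q\pi^2+1}$.

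Let $J'$ be the image of $J$ at the start of this power, with ends $a\le b$, and let $g=g_u$. We follow all walks for one period, to $g(J')$. Those that return to $J'$ satisfy~(b) and stop. Consider the points of $g(J')\setminus J'$ at or to the right of $b$. If there are any, then $g(b)>b$ and they lie in $[b,g(b)]$. This interval contains no fixed point of $g$, and $\kappa_u$ is monotone on it and takes two values. The situation to the left of $a$ is symmetric. So $g(J')\setminus J'$ is a union of at most four intervals with constant $\kappa_u$.

Each of these intervals follows $u$ for another $q\pi^2$ periods, and $\kappa_u$ grows by one in each period. So at the start of one of these periods $\kappa_u\equiv\theta_u$. By~(C) and Rule~3, condition~(a) holds there.
\end{proof}

A \emph{gap} of a partition of $U$ is a half-integer between two consecutive points of $U$ that lie in different parts.

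\begin{lemma}\label{lem:split}
In every state, $U$ has a partition into two parts that cuts no alive visible chord and has $O(\lambda^2\sqrt s)$ gaps. Each part contains the first points of at most $2s/3+O(\lambda^2\sqrt s)$ segments.
\end{lemma}
\begin{proof}
Take the cover of Lemma~\ref{lem:cover}. Group consecutive points of $U$ that lie in the same segment and in the same intervals of the cover. There are $O(\lambda^2s)$ groups. In the graph formed by $U$, its path edges and its alive visible chords, we contract all groups and all these chords. The result is planar. Each of its vertices is a set of points that is contained in a single set of the cover. We weight a vertex by the number of first points of segments in it.

By the planar separator theorem~\cite{LT}, removing $O(\lambda\sqrt s)$ vertices leaves two sides of weight at most $2s/3$ with no edge between them. For every removed vertex we choose a set of the cover that contains it. The first part consists of the first side and all points in the chosen sets, and the second part is the rest. The first part is saturated. Every gap is next to the first or last point in an interval of a chosen set. There are $O(\lambda^2\sqrt s)$ such intervals, and each contains the first point of at most one segment.
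\end{proof}

\subsection{The recursion}

For a number $s_0$, let $b=O(\lambda^2\sqrt{s_0})$ bound both $O$-terms of Lemma~\ref{lem:split} for all $s\le 2s_0$. We choose $s_0=O(q^4\lambda^4)$ such that $(8q^2+2)\,b<s_0/3$. We maintain the following invariant.
\begin{itemize}
\item[(D)] Every alive chord that is not visible has both endpoints in the same run.
\end{itemize}
We apply Rule~1 and start with the region of all points, one segment, and no visible chain. A region always starts with fewer than $s_0$ segments. We add arbitrary marks, one at a time, until $s=s_0$. If this is impossible, then the region has fewer than $s_0$ points and is a leaf of the recursion. Otherwise we perform $q$ rounds and then split the region.

\begin{description}
\item[Round.] Apply Lemma~\ref{lem:split} to the current state, and call the partition the \emph{candidate} of this round. For each of its gaps $z$ and each side, consider the alive chords that enclose $z$ and are not visible. They are nested. Expose the outermost $q$ chains that occur among them, or all if there are fewer. We expose one chain at a time: we make it visible, mark the ends of its span that lie in a run, and apply Rules~2 and~3. Then delete those of the considered chords that lie in the remaining chains.
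\item[Split.] Choose a round in which the total weight of the exposed chains is smallest. Delete all alive chords cut by its candidate, mark the gaps of the candidate, and recurse on its two parts. Both parts inherit all marks and visible chains.
\end{description}

\begin{proof}[Proof of Theorem~\ref{thm:chords}]
A round adds at most $4qb$ marks, so $s\le s_0+4q^2b\le 2s_0$ throughout. A segment of a new region starts at the first point of a segment of the chosen round, or at a mark added later. So a new region has at most
\[
\tfrac23(s_0+4q^2b)+b+4q^2b+b<s_0
\]
segments. In particular neither part is all of $U$, and the recursion terminates. After the chosen round, every alive chord that encloses one of its gaps is visible. So~(D) is maintained.

When a chain is exposed, it has an alive chord, and by~(D) all points under this chord lie in the current region. Any two chords of a chain are nested, so the chain cannot be exposed in two disjoint regions. It remains visible in all descendants of a region. Hence every chain is exposed at most once.

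By~(A), the chords that a round deletes from the remaining chains, for one gap and one side, weigh at most as much as each of the $q$ chains just exposed. So all these deletions together weigh at most $C/q$. Next consider a chord deleted by a split. It was not visible at the start of the chosen round, by Lemma~\ref{lem:split}. By~(D) it encloses a gap of the candidate, so its chain was exposed in that round. The chosen round exposes at most a $1/q$-fraction of the weight exposed in the region. So the splits also delete weight at most $C/q$. The expected total weight of deleted chords is therefore at most $13pC+2C/q\le\delta C$. We fix an outcome that attains this bound.

The recursion tree is a tree decomposition of the remaining graph. The bag of a leaf is its region. The bag of any other region consists of the first and last points of its runs and of the runs of its two parts. A point that is first or last in a run stays so in all descendants that contain it, so its bags form a path. Every remaining chord lies in a leaf. A path edge lies in a leaf or in the bag of the region whose split separates its endpoints. All bags have at most $6s_0$ points.
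\end{proof}

\section{Computing Steiner arborescences}\label{sec:computing}

In this section we turn the structural results into an algorithm. We first show how to improve a given solution, and then iterate.

\subsection{The dynamic program}

Let $S$ be a Steiner arborescence, and order the terminals by their first visit on the tour around $S$. Let $h$ be a constant, to be chosen below. A \emph{subproblem} is a triple $(I,B,D)$. Here $I$ is a union of at most $h$ intervals of terminals, and $B$ and $D$ are sets of at most $h$ vertices. We call the vertices in $D$ \emph{demands}. A set $A$ of arcs \emph{solves} the subproblem if
\begin{itemize}\itemsep0pt
\item every demand is the head of an arc of $A$, and
\item every terminal in $I$ and every tail of an arc of $A$ is the head of an arc of $A$ or lies in $B$.
\end{itemize}
The solutions of the \emph{main subproblem} $(\{t_1,\dots,t_k\},\{r\},\emptyset)$ are exactly the closed sets. If $A_1$ solves $(I_1,B_1,D_1)$ and $A_2$ solves $(I_2,B_2,D_2)$, then $A_1\cup A_2$ solves $(I,B,D)$ whenever
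\begin{equation}\label{eq:merge}
I=I_1\cup I_2,\qquad D\subseteq D_1\cup D_2,\qquad B_1\cup B_2\subseteq B\cup D_1\cup D_2 .
\end{equation}

A \emph{derivation} is a rooted binary tree of subproblems that satisfies~(\ref{eq:merge}) at every inner node, together with a solution of at most one arc for every leaf. Its cost is the sum of the costs at the leaves.

We keep a table with the cheapest known solution of every subproblem, initialized with the solutions of at most one arc. In one sweep we try all combinations~(\ref{eq:merge}). After $i$ sweeps, every entry costs at most as much as any derivation of depth at most $i$ of its subproblem. Costs are non-negative, so some cheapest derivation repeats no subproblem on a path from its root. There are $n^{O(h)}$ subproblems. Hence in time $n^{O(h)}$ we find a closed set that costs at most as much as any derivation of the main subproblem.

\begin{lemma}\label{lem:improve}
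Given a Steiner arborescence $S$, we can compute a Steiner arborescence of cost at most $\OPT+26\,\delta\,(c(S)+\OPT)$ in time $n^{O(w^3)}$.
\end{lemma}
\begin{proof}
Let $T$ be optimal, and let $F$ be the hybrid of Property~\ref{p:cost}. It suffices to find a derivation of the main subproblem of cost at most $c^*(F)$, for some $h=O(w^3)$ that depends only on $\delta$.

Let $\Gamma$ be the graph on the blocks whose edges are the path edges of $M_1$. It has maximum degree four. It is a minor of $M_1$, so by Property~\ref{p:tw} its treewidth is less than some $\tau=O(w)$. Put $j^*=40\tau$, $\Lambda=2\sigma(j^*)$ and $h=j^*\Lambda$.

We build the derivation from the top down. A node consists of a set $U$ of blocks and a set $D$ of demands. Every demand is assigned to a block of $U$ that carries an arc with this head. Writing $j(U)$ for the number of changes of $U$, we maintain
\begin{equation}\label{eq:inv}
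j(U)+|D|/\Lambda\le j^* .
\end{equation}
The subproblem of the node is $(I,B,D)$, where $I$ is the set of terminals with their point in $U$, and $B$ is the set of sources of $U$. By~(\ref{eq:inv}) and Property~\ref{p:sources}, it respects the bound $h$. The root of the derivation has all blocks and no demands. By Property~\ref{p:closed} its only possible source is $r$, so we can take the main subproblem there. A single block is a leaf, and is solved by the arc that it carries, if any. The leaves cost $c^*(F)$ in total.

Now let $U$ have at least two blocks. We weight each block by its number of edges in $\Gamma$ that leave $U$, plus $1/\Lambda$ if it has a demand. A block weighs at most five, and the total weight $W$ is the left side of~(\ref{eq:inv}). If $W\le 20\tau$, we split off an arbitrary block. Otherwise we use the bound on the treewidth: there are at most $\tau$ blocks whose removal divides $U$ into two sides of weight at most $2W/3$ with no edge between them. We add these blocks to one side. Both parts then weigh at most $2W/3+5\tau<W$, so both are non-empty. In either case we have parts $U_1$ and $U_2$ with at most $4\tau$ edges between them, each of weight at most $32\tau$.

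The old demands stay with their blocks. We have $j(U_i)\le 36\tau$, so $U_1$ and $U_2$ together have at most $\Lambda$ sources. Each of these that is not a source of $U$ is the head of an arc carried by a block of $U$. We make it a demand of that block. Then~(\ref{eq:merge}) holds, and the left side of~(\ref{eq:inv}) is at most $36\tau+1\le j^*$ for both parts.
\end{proof}

\subsection{The approximation scheme}

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1/2]$ there is a deterministic algorithm that, given a planar directed acyclic graph with non-negative arc costs, a root and a set of terminals, computes a Steiner arborescence of cost at most $(1+\eps)\OPT$. It uses $n^{f(\eps)}$ operations, where $f(\eps)=2^{2^{O(\eps^{-1}\log\eps^{-1})}}$.
\end{theorem}
\begin{proof}
Let $\eta=\eps/5$ and $\delta=\eta/26$. We start with a shortest-path arborescence $S_0$ to the terminals, so that $c(S_0)\le k\cdot\OPT$. Applying Lemma~\ref{lem:improve} repeatedly gives solutions with $c(S_{i+1})\le(1+\eta)\OPT+\eta\,c(S_i)$. Hence
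\[
c(S_i)\le\Bigl(\frac{1+\eta}{1-\eta}+\eta^i k\Bigr)\OPT .
\]
For $i=\lceil\log_2k\rceil+1$ this is at most $(1+5\eta)\OPT$.
\end{proof}

The operations on costs are comparisons and sums of input costs, so the running time is also polynomial in the bit model.

\begin{cor}
The following problems have a PTAS, for arbitrary non-negative costs on edges and vertices.
\begin{enumerate}\itemsep0pt
\item Find the cheapest Steiner arborescence in a planar directed acyclic graph.
\item Given a directed or undirected planar graph with positive edge lengths, which may differ from the costs, find the cheapest tree that contains a shortest path from the root to every terminal.
\item Given a plane straight-line network and an angle $\alpha<\pi/2$, find the cheapest flux tree that consists of edges of the network.
\end{enumerate}
\end{cor}
\begin{proof}
Every vertex of an arborescence other than the root has exactly one incoming arc. So we can add the cost of each vertex to all arcs that enter it, which settles the first problem. For the second, keep the arcs $(u,v)$ whose length equals the distance from $r$ to $v$ minus the distance from $r$ to $u$. For the third, keep the edges that satisfy the angle restriction along their whole length, and direct them away from $r$. In both cases the distance from $r$ strictly increases along every arc. So we obtain a planar acyclic graph, whose Steiner arborescences are exactly the inclusion-minimal feasible trees.
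\end{proof}

In a planar digraph with directed cycles, the dynamic program still finds a cheap closed set, but a terminal may then be supplied by a cycle that the root does not reach. We leave open whether there is a PTAS for such graphs.

\end{document}
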